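\documentclass[12pt]{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}

\setlist[enumerate,1]{label={\rm(\roman*)},leftmargin=2.4em}

\def\F{\mathbb F}
\def\C{\mathcal C}
\def\G{\Gamma}
\newcommand{\dle}{\mathrel{\dot\leq}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Distance-regular graphs with Grassmann parameters]{Large cliques and the classification of distance-regular graphs with Grassmann parameters at large diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The intersection numbers of a $Q$-polynomial distance-regular graph come from an irreducible module of an Askey--Wilson algebra, and the classification problem of Bannai and Ito asks for all graphs behind a given module. We solve this problem for the Grassmann parameters at large diameter. There is an absolute constant $D_0$ such that every distance-regular graph of diameter $D\geq D_0$ with the intersection numbers of $J_q(n,D)$ is either $J_q(n,D)$ or, when $n=2D+1$, the twisted Grassmann graph of van Dam and Koolen. The new cases are $n=2D+1$ for all $q$, and $n=2D+2$ for $q=2,3$.
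\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

The following conventions are in force. Graphs are finite and simple, and $\partial$ is the path distance. For a vertex $x$ of a graph $\G$, the set of vertices at distance $i$ from $x$ is $\G_i(x)$, and $\G(x)=\G_1(x)$. The intersection numbers of a distance-regular graph are written $p^h_{ij}$, $a_i$, $b_i$, $c_i$, and $k=b_0$, as in \cite{BCN}. We fix an integer $q\geq 2$ and put $[i]=(q^i-1)/(q-1)$.

The Askey--Wilson algebras \cite{Zhe,T11} encode the polynomials of the Askey scheme. Huang \cite{H15,H24} classified the finite-dimensional irreducible modules of the universal Askey--Wilson algebra away from roots of unity, and those with marginal weights at roots of unity. A principal motivation for such work is the theory of $P$- and $Q$-polynomial association schemes, or equivalently of $Q$-polynomial distance-regular graphs. Such a graph has a primary module \cite{T92}, which is an irreducible module of an Askey--Wilson algebra and records exactly the intersection numbers. Bannai and Ito \cite{BI} proposed to classify these graphs when the diameter is large; see \cite{DKT} for a survey. The part of their problem that the module cannot settle is to find all graphs with given intersection numbers. We take up this part for the Grassmann parameters, which belong to the dual $q$-Hahn polynomials.

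\begin{defn}
Let $q$ be a prime power.
\begin{enumerate}
\item The {\it Grassmann graph} $J_q(n,D)$ has as vertices the $D$-dimensional subspaces of $\F_q^n$. Two of them are adjacent if they meet in dimension $D-1$.
\item Let $H$ be a hyperplane of $\F_q^{2D+1}$. The {\it twisted Grassmann graph} $\tilde J_q(2D+1,D)$ has as vertices the $(D+1)$-dimensional subspaces not contained in $H$ and the $(D-1)$-dimensional subspaces of $H$. Vertices $x,y$ are adjacent if $\dim x+\dim y-2\dim(x\cap y)=2$.
\end{enumerate}
\end{defn}

For $n\geq 2D$ the graph $J_q(n,D)$ is distance-regular of diameter $D$, with
\begin{equation}\label{e:array}
b_i=q^{2i+1}[D-i][n-D-i],\qquad c_i=[i]^2\qquad(0\leq i\leq D).
\end{equation}
Van Dam and Koolen \cite{vDK} discovered that $\tilde J_q(2D+1,D)$ is distance-regular with the same intersection numbers as $J_q(2D+1,D)$, although the two are not isomorphic. The closest earlier results are as follows.

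\begin{thm}[Metsch \cite{M95,M99}; Gavrilyuk and Koolen \cite{GK}]\label{thm:known}
Let $\G$ be a distance-regular graph of diameter $D\geq3$ satisfying \eqref{e:array}. Then $q$ is a prime power and $\G\cong J_q(n,D)$ in each of the following cases:
\begin{enumerate}
\item $n\geq 2D+4$; or $n=2D+3$ and $q\geq3$; or $n=2D+2$ and $q\geq 4$.
\item $n=2D$ and $D\geq 9$.
\end{enumerate}
\end{thm}

The case $n=2D+3$, $q=2$ was treated in \cite{KLG}, and Lv and Koolen \cite{LK} extended Metsch's method to general classical parameters. That method produces cliques meeting the Delsarte bound through every edge, so it cannot reach $n=2D+1$, where the twisted graph has no such system of cliques. Whether further graphs exist for $n=2D+1$ and large $D$ is recorded as unknown in \cite{KGLY}, already for $q=2$. Our main result answers this question and settles all remaining cases at large diameter.

\begin{thm}\label{thm:main}
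There is an absolute constant $D_0$ with the following property. Let $q\geq 2$, $D\geq D_0$ and $n\geq 2D$ be integers, and let $\G$ be a distance-regular graph of diameter $D$ satisfying \eqref{e:array}. Then $q$ is a prime power, and either $\G\cong J_q(n,D)$, or $n=2D+1$ and $\G\cong\tilde J_q(2D+1,D)$.
\end{thm}

The constant $D_0$ does not depend on $q$. It is effective, but we have not computed it. By Theorem \ref{thm:known} we may and do assume from now on that
$$
n-2D\in\{1,2,3\},\qquad D\geq D_0 .
$$

\begin{defn}
A {\it large clique} of $\G$ is a maximal clique with at least $q^{D/2}$ vertices. An edge is {\it ordinary} if it lies in exactly two large cliques, and {\it special} otherwise.
\end{defn}

Theorem \ref{thm:main} is the combination of the next two theorems.

\begin{thm}\label{thm:ordinary}
If every edge of $\G$ is ordinary, then $q$ is a prime power and $\G\cong J_q(n,D)$.
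\end{thm}

\begin{thm}\label{thm:special}
If $\G$ has a special edge, then $n=2D+1$, $q$ is a prime power and $\G\cong\tilde J_q(2D+1,D)$.
\end{thm}

We represent the vertices by unit vectors with inner products $q^{-\partial(x,y)}$. Averaging over a large clique gives a new vector, which behaves like a vertex at distance $\frac12$ from the members of the clique. A second averaging gives virtual vertices. Terwilliger's balanced set condition \cite{T95} then turns into linear relations among these vectors, and the relations are rigid enough to determine the neighborhood of every pair of vertices at distance two. The idea of treating a large clique as a vertex goes back to Hoffman \cite{Hof}. Large cliques in the local graphs of $\G$ were produced in \cite{KGLY} by the argument of Bose and Laskar \cite{BL}, which we also use. Our last step reverses the switching by which Munemasa \cite{Mun} obtains the twisted graph from the Grassmann graph.

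The paper is arranged as follows. Section \ref{s:cliques} collects the basic properties of large cliques. Section \ref{s:nodes} introduces the averaged vectors, and Section \ref{s:relations} derives the relations among them. Section \ref{s:weights} determines the sizes of the large cliques. Section \ref{s:ordinary} contains the proof of Theorem \ref{thm:ordinary}. Section \ref{s:partition} studies the special edges, and Section \ref{s:special} contains the proof of Theorem \ref{thm:special}.

\section{The large cliques}\label{s:cliques}

Put
$$
R=q^{n-2D},\qquad t=\sqrt q,\qquad X=q^D .
$$
We write $f\lesssim g$ or $g\gtrsim f$ if $|f|\leq q^Kg$ for an absolute constant $K$. A number or vector is {\it negligible} if its norm is $\lesssim X^{-c}$ for an absolute constant $c>0$. We write $f\doteq g$ if $f-g$ is negligible, and $f\dle g$ if $f$ is at most $g$ plus a negligible number. The constants never depend on the vertices or cliques considered, and only finitely many constants occur. We take $D_0$ so large that each negligible quantity that occurs is smaller than each positive quantity $\gtrsim1$ that occurs. In particular, integers that differ negligibly are equal.

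From \eqref{e:array} we get
$$
k=q[D][n-D],\qquad a_1=q[D]+q[n-D]-q-1,\qquad a_2=(q+1)(a_1-q^2-q).
$$
Hence $a_1\gtrsim X$ and $a_1^2/k\doteq q(R+1)^2/R$. For bounded $i$ we have $c_i\lesssim1$ and $a_i\lesssim X$. Along a walk from $x$ to $y$ of length at most $\partial(x,y)+1$, all steps but at most one decrease the distance to $y$, and none increases it. So for bounded $i,j$,
\begin{equation}\label{e:pij}
p^{i+j}_{ij}\lesssim 1,\qquad p^{i+j-1}_{ij}\lesssim X .
\end{equation}

The graph $\G$ has classical parameters $(D,q,q,q[n-D])$, so it is $Q$-polynomial \cite[Corollary 8.4.2]{BCN}. Put $\lambda_1=q[D]-q-1$ and $\lambda_2=q[n-D]-q-1$. The Terwilliger polynomial gives the following.

\begin{lem}[Section 4, \cite{GK15}]\label{lem:local}
For any vertex $x$, the eigenvalues of the graph induced on $\G(x)$, on the orthogonal complement of the all-ones vector, lie in $[-q-1,-1]\cup[\lambda_1,\lambda_2]$.
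\end{lem}

\begin{lem}\label{lem:vectors}
The vertices of $\G$ can be identified with vectors of a Euclidean space so that $\ip xy=q^{-\partial(x,y)}$ for all $x,y$, and so that whenever $\partial(x,y)=2$,
\begin{equation}\label{e:balanced}
\sum_{z\in\G(x)\cap\G_2(y)}z\;-\sum_{z\in\G(y)\cap\G_2(x)}z=\frac{a_2}{q+1}(x-y).
\end{equation}
\end{lem}
\begin{proof}
The cosine sequence of the second largest eigenvalue is $u_i=1-\kappa(1-q^{-i})$, where $\kappa=(q^n-1)/((q^D-1)(q^{n-D}-1))>1$. For the corresponding representation, the balanced set condition \cite{T95} says that the left side of \eqref{e:balanced} equals $a_2\frac{u_1-u_2}{1-u_2}(x-y)$, and $\frac{u_1-u_2}{1-u_2}=\frac1{q+1}$. Append a coordinate $\sqrt{\kappa-1}$ to every vector and divide by $\sqrt\kappa$. This preserves \eqref{e:balanced} and gives the required inner products.
\end{proof}

The {\it weight} of a clique $C$ is $\nu(C)=|C|/a_1$. The weight of a set of cliques is the sum of their weights. For $y\notin C$ put $\psi(y,C)=|\G(y)\cap C|$. Define
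$$
M(\nu)=q\,\nu(1-\nu)\frac{(R+1)^2}{R}.
$$

\begin{lem}\label{lem:clique}
Let $C$ be a maximal clique.
\begin{enumerate}
\item $\psi(y,C)\leq c_2$ for all $y\notin C$. Hence $C$ shares at most $c_2$ vertices with any other maximal clique.
\item If $C$ is not large then $|C|\lesssim1$. If $C$ is large then $\frac1{R+1}\dle\nu(C)\dle\frac R{R+1}$.
\item If $C$ is large and $z\in C$, then the mean of $\psi(y,C)-1$ over $y\in\G(z)\setminus C$ is $\doteq M(\nu(C))$.
\end{enumerate}
\end{lem}
\begin{proof}
(i): Some vertex of $C$ is not adjacent to $y$, and it is adjacent to all of $\G(y)\cap C$.

(ii): Fix $z\in C$ and put $s=|C|-1$. Let $A_z$ be the adjacency matrix of $\G(z)$ and $\chi$ the characteristic vector of $C\setminus\{z\}$. By Lemma \ref{lem:local} the matrix $(A_z+I)(A_z-\lambda_1I)$ is positive semidefinite. Evaluating it on $\chi$ gives
$$
0\leq s^2(s-1-\lambda_1)+\sum_{y\in\G(z)\setminus C}(\psi(y,C)-1)^2\leq s^2(s-1-\lambda_1)+c_2sa_1 .
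$$
So $s(\lambda_1+1-s)\lesssim\lambda_1$ if $s\leq\lambda_1$, and then $s\lesssim 1$ or $\lambda_1-s\lesssim1$. The upper estimate is the Delsarte bound $|C|\leq q[n-D]+1$ \cite[Proposition 4.4.6]{BCN}.

(iii): The sum of $\psi(y,C)-1$ over these $k-s$ vertices is $s(a_1+1-s)$.
\end{proof}

It follows from Lemma \ref{lem:clique}(ii) that every large clique $C$ satisfies
\begin{equation}\label{e:M}
q\dle M(\nu(C)),\qquad\text{and}\qquad M(\nu(C))\dle q\ \Longrightarrow\ \min\{\nu(C),1-\nu(C)\}\doteq\tfrac1{R+1}.
\end{equation}

\begin{lem}\label{lem:bessel}
Let $v,e_1,\dots,e_m$ be vectors of norm $\lesssim1$ with $\ip{e_i}{e_j}\doteq0$ for $i\neq j$.
\begin{enumerate}
\item If $\ip{e_i}v\gtrsim1$ for all $i$, then $m\lesssim1$.
\item If $m\geq X^{1/2}$, then $\ip{e_i}v\doteq0$ for all but a negligible fraction of the $i$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $\ip{e_i}{v}\geq\eta>0$ for $l$ indices $i$. The Cauchy--Schwarz inequality, applied to the mean of these $e_i$, gives $\eta^2\lesssim l^{-1}+\varepsilon$ with $\varepsilon$ negligible. This proves (i). For (ii) take $l=\lceil X^{1/4}\rceil$ and use both $v$ and $-v$.
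\end{proof}

The next lemma is the argument of Bose and Laskar.

\begin{lem}\label{lem:cover}
Suppose that in a graph every independent set has $\lesssim1$ vertices, and any two nonadjacent vertices have $\lesssim1$ common neighbors. Then after deleting $\lesssim1$ vertices, the vertex set can be partitioned into $\lesssim1$ cliques.
\end{lem}
\begin{proof}
Take an independent set $I$ of maximum size and delete the vertices with at least two neighbors in $I$. Each $z\in I$ forms a clique together with the vertices whose only neighbor in $I$ is $z$, since otherwise $I$ could be enlarged.
\end{proof}

\begin{lem}\label{lem:cover2}
Let $\partial(x,y)=h\in\{1,2\}$. All but $\lesssim1$ vertices of $\G(x)\cap\G_h(y)$ lie in $\lesssim1$ large cliques through $x$. If $h=1$ these cliques can be chosen through $y$ as well.
\end{lem}
\begin{proof}
For $z$ in an independent subset, the vectors $z-x/q$ are orthogonal and have inner product $q^{-h}-q^{-h-1}$ with $y$. So Lemmas \ref{lem:bessel}(i) and \ref{lem:cover} apply. Add $x$ to each resulting clique, and also $y$ if $h=1$. Extend to maximal cliques and use Lemma \ref{lem:clique}(ii).
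\end{proof}

\section{The nodes and their distances}\label{s:nodes}

A {\it pencil} is a family of at least $X^{1/2}$ vectors $u_i$ with $\ip{u_i}{u_i}\doteq1$ and $\ip{u_i}{u_j}\doteq q^{-1}$ for $i\neq j$. Its {\it center} $u$ is $t$ times the mean of the $u_i$. Then $\ip uu\doteq1$ and $\ip u{u_i}\doteq t^{-1}$, and the vectors $u_i-u/t$ have negligible mutual inner products. By Lemma \ref{lem:bessel}(ii), for every $v$ of norm $\lesssim1$,
\begin{equation}\label{e:generic}
\ip{u_i}v\doteq t^{-1}\ip uv\qquad\text{for all but a negligible fraction of the $i$}.
\end{equation}

The vertices of a large clique form a pencil. We identify the clique with its center. By \eqref{e:generic}, the inner product of any two vertices or large cliques is $\doteq$ a power of $t$. A {\it point} is a vertex of $\G$ or the center of a pencil consisting of large cliques. A {\it node} is a point or a large clique. Using \eqref{e:generic} again, any two nodes $u,v$ satisfy
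$$
\ip uv\doteq t^{-d(u,v)}
$$
for some integer $d(u,v)\geq0$, which is odd precisely when one is a point and the other a clique. We call $d(u,v)$ their {\it distance}. It is uniquely determined when it is at most $20$, and no larger value will matter. For vertices $d(x,y)=2\partial(x,y)$.

Points at distance $0$ differ negligibly. We identify them, keeping a vertex as the representative when there is one. Distinct large cliques have distance at least $2$ by Lemma \ref{lem:clique}(i). Nodes at distance $1$ are called {\it incident}. A vertex is incident with a large clique if and only if it lies in it. The word ``adjacent'' always refers to $\G$.

\begin{lem}\label{lem:triangle}
For nodes $u,v,w$ the following statements hold:
\begin{enumerate}
\item $d(u,w)\leq d(u,v)+d(v,w)$, provided the right side is at most $10$.
\item If $d(u,v)\leq 6$, then $\lesssim1$ of the nodes incident with $u$ have distance $d(u,v)-1$ from $v$. The others have distance $d(u,v)+1$.
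\item If $u,w$ are large cliques at distance $4$, then $\lesssim1$ large cliques have distance $2$ from both.
\end{enumerate}
\end{lem}
\begin{proof}
Large cliques have $\gtrsim X$ vertices and meet pairwise in $\lesssim1$ vertices. So by \eqref{e:pij}, for bounded $i,j$:
\begin{enumerate}
\item[$(*)$] if $\partial(x,y)=i+j-1$, then $\lesssim1$ large cliques have most of their vertices in $\G_i(x)\cap\G_j(y)$.
\end{enumerate}

(i): By \eqref{e:generic}, replacing $u$ by a typical member of its pencil adds $1$ to both sides, and likewise for $w$. So we may assume that $u,w$ are vertices, with the right side at most $14$. The case of a vertex $v$ is clear. Let $v$ be a clique with $d(u,v)=2i-1$ and $d(v,w)=2j-1$. Most of its vertices lie in $\G_i(u)\cap\G_j(w)$, so $\partial(u,w)\leq i+j-1$ by \eqref{e:pij}, as required. Let $v$ be the center of a pencil of cliques, with $d(u,v)=2i-2$ and $d(v,w)=2j-2$. The previous case applies to most cliques of the pencil and gives $\partial(u,w)\leq i+j-1$. Equality is excluded by $(*)$.

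(ii): By (i) and parity, distinct nodes incident with $u$ have distance $2$, and their distances from $v$ are $d(u,v)\pm1$. Apply Lemma \ref{lem:bessel}(i) to the vectors $u'-u/t$, where $u'$ runs over those closer to $v$.

(iii): Choose $x\in u$ and $y\in w$ with $\partial(x,y)=3$. By (i), each clique in question has distance $3$ from $x$ and $y$. Apply $(*)$ with $i=j=2$.
\end{proof}

We use Lemma \ref{lem:triangle}(i) without further mention. If the $u_i$ are distinct nodes incident with $u$, then the vectors $u_i-u/t$ have negligible mutual inner products. Therefore
\begin{equation}\label{e:spread}
\sum_i\gamma_iu_i\doteq t^{-1}\Big(\sum_i\gamma_i\Big)u\qquad\text{if $0\leq\gamma_i\lesssim X^{-1}$ and $\sum_i\gamma_i\lesssim1$}.
\end{equation}

\begin{lem}\label{lem:cross}
Let $u,v$ be nodes at distance $2$. At most $q+1$ nodes are incident with both. Suppose there are exactly $q+1$, and let $w$ be a node with $d(w,u)=d(w,v)=d\in\{2,3\}$. Then exactly one of the $q+1$ nodes has distance $d-1$ from $w$.
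\end{lem}
\begin{proof}
If $w_0,\dots,w_q$ are distinct nodes incident with $u$ and $v$, then expanding the squared norm of the difference shows that
$$
t(u+v)\doteq w_0+\dots+w_q .
$$
A further such node could replace $w_0$, so it would equal $w_0$. If $m$ of the $w_i$ have distance $d-1$ from $w$, then the inner product with $t^{d+1}w$ gives $2q=(q+1)+m(q-1)$. So $m=1$.
\end{proof}

\section{The linear relations among the nodes}\label{s:relations}

For vertices $x,y$ with $\partial(x,y)=2$, put $\mu(x,y)=\G(x)\cap\G(y)$, a set of $(q+1)^2$ vertices. Let $\C(x,y)$ be the set of large cliques through $x$ at distance $3$ from $y$. It contains every large clique through $x$ that meets $\mu(x,y)$.

\begin{lem}\label{lem:R}
\begin{enumerate}
\item The large cliques containing a given edge have total weight $\doteq1$. Their number is at least $2$ and at most $q+1$.
\item If $\partial(x,y)=2$, then $\C(x,y)$ has weight $\doteq q+1$ and
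\begin{equation}\label{e:R}
\sum_{C\in\C(x,y)}\nu(C)\,C-\sum_{C\in\C(y,x)}\nu(C)\,C\doteq t(x-y).
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
(i): Combine Lemmas \ref{lem:clique}, \ref{lem:cover2} and \ref{lem:cross}.

(ii): By Lemma \ref{lem:triangle}(ii) the set $\C(x,y)$ has $\lesssim1$ members, each contained in $\G_2(y)$ up to $\lesssim1$ vertices. Every other large clique through $x$ has $\lesssim1$ vertices in $\G_2(y)$. By Lemma \ref{lem:cover2}, the set $\G(x)\cap\G_2(y)$ is thus the disjoint union of the members of $\C(x,y)$, up to $\lesssim1$ vertices. Since $a_2/a_1\doteq q+1$, the statement follows from \eqref{e:balanced}.
\end{proof}

For a vertex $x$ and a point $p$ with $d(x,p)=2$, let $W(x,p)$ be the weight of the set of large cliques incident with both. If $p$ is a vertex then $W(x,p)\doteq1$.

\begin{lem}\label{lem:W}
Up to a negligible error, $W(x,p)$ depends only on $p$.
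\end{lem}
\begin{proof}
Suppose that $d(x,p)=d(y,p)=2$ and $\partial(x,y)=2$. Every large clique incident with $x$ and $p$ belongs to $\C(x,y)$, and the other members of $\C(x,y)$ have distance $3$ from $p$. The same holds with $x,y$ exchanged. So the inner product of \eqref{e:R} with $p$ gives $W(x,p)\doteq W(y,p)$. If $p$ is not a vertex and $d(x,p)=d(x',p)=2$, then a typical vertex $y$ of a typical clique in the pencil of $p$ serves for both $x$ and $x'$.
\end{proof}

We write $W(p)$ for this value. Now let $x$ be a vertex and $B$ a large clique with $d(x,B)=3$. Let $\C(x,B)$ be the set of large cliques through $x$ at distance $2$ from $B$. Let $P(x,B)$ be the set of points incident with $B$ at distance $2$ from $x$. Both sets have $\lesssim1$ members. Note that $\C(x,B)\subseteq\C(x,y)$ for every $y\in B\cap\G_2(x)$.

\begin{prop}\label{prop:hex}
Let $d(x,B)=3$. Then the following statements hold:
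\begin{enumerate}
\item $\C(x,B)$ has weight $\doteq1+q\nu(B)$.
\item $\nu(B)\dle W(p)$ for all $p\in P(x,B)$, and $\sum_{p\in P(x,B)}(W(p)-\nu(B))\doteq q+1-\nu(B)$.
\item For $C\in\C(x,B)$, the sum of $W(p)-\nu(B)$ over the points $p$ incident with both $B$ and $C$ is $\doteq q\nu(C)+1-\nu(B)$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $\nu=\nu(B)$, and let $y\in B\cap\G_2(x)$. This set omits $\lesssim1$ vertices of $B$.

(i): Let $\sigma$ be the weight of $\C(x,B)$. The inner product of \eqref{e:R} with $B$ reads
$$
\frac{q+1}{q^2}+\sigma\,\frac{q-1}{q^2}-\frac{q+1}{q}-\nu\,\frac{q-1}q\doteq\frac1q-1 ,
$$
so $\sigma\doteq1+q\nu$.

(ii), (iii): We average \eqref{e:R} over $y$. A clique through $x$ outside $\C(x,B)$ has distance $4$ from $B$, so it belongs to $\C(x,y)$ for only $\lesssim1$ vertices $y$. By (i) and \eqref{e:spread}, the first sum in \eqref{e:R} averages to
$$
\sum_{C\in\C(x,B)}\nu(C)\,C+t(1-\nu)x
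$$
up to a negligible error. The second sum averages to $\nu B$ plus a combination of the cliques in
$$
\mathcal F=\{C: d(C,B)=2,\ d(C,x)=3\}.
$$
The coefficients are nonnegative, are $\lesssim X^{-1}$, and have sum $\doteq q+1-\nu$.

Join two members of $\mathcal F$ when their distance is $2$; otherwise it is $4$. On an independent set, the vectors $C-B/q$ have negligible mutual inner products, and their inner product with $x$ is $\doteq t^{-3}-t^{-5}$. By Lemmas \ref{lem:bessel}(i) and \ref{lem:triangle}(iii), Lemma \ref{lem:cover} applies to $\mathcal F$. The deleted members and the classes with fewer than $X^{1/2}$ members contribute negligibly. Each remaining class is a pencil whose center lies in $P(x,B)$. By \eqref{e:spread} we arrive at
\begin{equation}\label{e:H}
\sum_{C\in\C(x,B)}\nu(C)\,C-t\nu x+(1-\nu)B\doteq t^{-1}\sum_{p\in P(x,B)}\omega_p\,p ,
\end{equation}
where $\omega_p\geq0$ and $\sum\omega_p\doteq q+1-\nu$.

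Put $s=1-q^{-1}$. For $p\in P(x,B)$, every large clique incident with $x$ and $p$ lies in $\C(x,B)$. So the inner product of \eqref{e:H} with $tp$ is
$$
\frac{1+q\nu}q+sW(p)+1-2\nu\doteq\frac{q+1-\nu}q+s\,\omega_p .
$$
Hence $\omega_p\doteq W(p)-\nu$, which proves (ii). The inner product of \eqref{e:H} with $C\in\C(x,B)$ is
$$
s\,\nu(C)+\frac{2-\nu}q\doteq\frac{q+1-\nu}{q^2}+\frac sq\sum_p\omega_p ,
$$
where $p$ runs over the points incident with $B$ and $C$. This proves (iii).
\end{proof}

The neighbors of $x$ in $B$ belong to $P(x,B)$. So Proposition \ref{prop:hex}(ii) gives
\begin{equation}\label{e:psi}
\psi(x,B)\dle 1+\frac q{1-\nu(B)} .
\end{equation}

\begin{prop}\label{prop:pair}
Let $B,C$ be large cliques at distance $2$, and let $p_1,\dots,p_m$ be the points incident with both. Then
$$
\sum_{i=1}^mW(p_i)\doteq1+q\nu(C)+(m-1)\nu(B).
$$
If $m\neq q+1$ then $\nu(B)\doteq\nu(C)$.
\end{prop}
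\begin{proof}
Apply Proposition \ref{prop:hex}(iii) to a vertex $x\in C\setminus B$. Exchanging $B$ and $C$ and subtracting gives $(q+1-m)(\nu(B)-\nu(C))\doteq0$.
\end{proof}

\section{The weights of the large cliques}\label{s:weights}

For a large clique $C$ put $\phi(C)=\min\{\nu(C),1-\nu(C)\}$.

\begin{lem}\label{lem:equal}
If an edge lies in exactly $\tau\geq3$ large cliques, then each of them has weight $\doteq1/\tau$. Any two large cliques with a common edge have $\phi$-values that differ negligibly.
\end{lem}
\begin{proof}
Let $B,C,E$ be three large cliques containing the edge. Then $E$ is incident with two of the points common to $B$ and $C$. By Lemma \ref{lem:cross} the number of these points is not $q+1$. So $\nu(B)\doteq\nu(C)$ by Proposition \ref{prop:pair}. Now use Lemma \ref{lem:R}(i).
\end{proof}

\begin{lem}\label{lem:values}
\begin{enumerate}
\item For each large clique $B$, either $\phi(B)\doteq1/(R+1)$, or $\phi(B)\doteq1/\tau$ where $\tau$ is the number of large cliques on some special edge.
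\item If a special edge lies in exactly $\tau$ large cliques, then either $\tau=q+1$ and $R=q$, or $\tau=3$, $R=4$ and $q\in\{2,4\}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $B$ be a large clique and put $\nu=\nu(B)$. Call $y\notin B$ {\it good} if any two neighbors of $y$ in $B$ lie together with $y$ in exactly one large clique. By Lemmas \ref{lem:clique}(i) and \ref{lem:cover2}, each edge of $B$ spoils $\lesssim1$ vertices. Thus $\lesssim X^2$ edges join $B$ to vertices outside $B$ that are not good, while $\gtrsim X^3$ edges leave $B$. By Lemma \ref{lem:clique}(iii) there is a good vertex $y$ such that $\psi=\psi(y,B)$ satisfies
$$
M(\nu)\dle\psi-1 .
$$
By \eqref{e:M} we have $\psi\geq3$. For $z\in\G(y)\cap B$ let $\mathcal B_z$ be the set of large cliques on the edge $yz$. These $\psi$ sets have weight $\doteq1$ and are contained in $\C(y,B)$. Any two of them share exactly one clique, and that clique has an edge in common with $B$. So every clique $C$ in any $\mathcal B_z$ has $\phi(C)\doteq\phi(B)$.

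(i): If some edge within $\{y\}\cup(\G(y)\cap B)$ is special, then the second alternative holds by Lemma \ref{lem:equal}. Otherwise the $\mathcal B_z$ are pairs, so either $\psi=3$ or they have a common member. A common member has weight $\doteq1-\nu$, and then $1-\nu+\psi\nu\dle1+q\nu$ by Proposition \ref{prop:hex}(i). In both cases $\psi\leq q+1$, and \eqref{e:M} applies.

(ii): Take $B$ on the special edge, so $\nu\doteq1/\tau$. If $\psi\leq q+1$, then \eqref{e:M} gives $R+1=\tau\leq q+1$, so $R=q$ and $\tau=q+1$. Assume $\psi\geq q+2$.

Measure weights in units of $1/\tau$. Each $\mathcal B_z$ consists either of $\tau$ cliques of weight $1$, or of two cliques of weights $1$ and $\tau-1$. Their union has weight at most $\tau+q$. If all $\mathcal B_z$ had a common member, then $\tau-1+\psi\leq\tau+q$ or $1+\psi(\tau-1)\leq\tau+q$, against $\psi\geq q+2$. So there is no common member.

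Suppose that some $\mathcal B_z$ is a pair $\{C,E\}$ with $E$ of weight $\tau-1$. Some set avoids $C$, so it is a pair $\{C',E\}$. A set avoiding $E$ contains $C$ and $C'$, so there is exactly one such set, and it has $\tau$ members. It meets the sets containing $E$ in distinct members. Hence $\psi\leq\tau+1$, which forces $\tau=q+1$ and $\psi=q+2$. Now
$$
M\Big(\frac1{q+1}\Big)=\frac{q^2(R+1)^2}{(q+1)^2R}\dle q+1 ,
$$
and this holds only if $R=q$ or $(q,R)=(2,4)$.

Suppose finally that every $\mathcal B_z$ has $\tau$ members. Each clique is avoided by some $\mathcal B_z$, so it belongs to at most $\tau$ of the sets. Hence $\psi-1\leq\tau(\tau-1)$. As $R\geq q$, this gives
$$
\frac{(\tau-1)(q+1)^2}{\tau^2}\leq M(1/\tau)\dle\tau(\tau-1),\qquad\text{so}\qquad(q+1)^2\leq\tau^3 .
$$
On the other hand, apply the Cauchy--Schwarz inequality to the incidences between $q+2$ of the sets and the at most $q+\tau$ cliques. It gives $(q+2)\tau^2\leq(q+\tau)(q+\tau+1)$, which implies $q\geq(\tau-1)^2$. The two inequalities force $\tau=3$ and $q=4$. Then $M(1/3)\dle6$ forces $R=4$.
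\end{proof}

\begin{prop}\label{prop:weights}
There is a number $\nu$ such that $\phi(C)\doteq\nu$ for all large cliques $C$, and one of the following holds:
\begin{enumerate}
\item $\nu=1/(R+1)$ and all edges are ordinary.
\item $\nu=1/(q+1)$, $R=q$ and there is a special edge.
\item $\nu=1/3$, $R=4$, $q\in\{2,4\}$ and there is a special edge.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{lem:values}, each $\phi(C)$ is $\doteq1/(R+1)$ or $\doteq1/3$. It suffices to show that only one value occurs. By Lemma \ref{lem:equal} each edge receives a value from its cliques. Suppose that two different values occur at a vertex $x$, and split $\G(x)$ into $S$ and $S'$ accordingly, with $|S|\leq|S'|$. By Lemma \ref{lem:cover2}, each vertex of $S$ has $\lesssim1$ neighbors in $S'$. By Lemma \ref{lem:local}, the number of edges between $S$ and $S'$ is at least $(a_1-\lambda_2)|S||S'|/k\geq q[D]\,|S|/2$. This is a contradiction. Since $\G$ is connected, the result follows.
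\end{proof}

From now on $\nu$ denotes this number. A large clique is {\it light} if its weight is $\doteq\nu$ and {\it heavy} if its weight is $\doteq1-\nu$. An ordinary edge lies in one light and one heavy clique. A special edge lies in $1/\nu$ light cliques and in no heavy clique. In particular, two heavy cliques share at most one vertex.

\section{Proof for Theorem \ref{thm:ordinary}}\label{s:ordinary}

\begin{lem}\label{lem:F}
A light and a heavy clique with a common vertex are incident with exactly $q+1$ common points, each with $W(p)\doteq1$. If both belong to $\C(x,y)$, then they contain at most one common vertex of $\mu(x,y)$.
\end{lem}
\begin{proof}
By Proposition \ref{prop:pair} there are $q+1$ common points, and the sum of their $W$-values is $\doteq q+1$. The common vertex has $W\doteq1$. Computing $W(p)$ at that vertex gives $1\dle W(p)$ for each of the others. The last statement follows from Lemma \ref{lem:cross} with $w=y$.
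\end{proof}

\begin{lem}\label{lem:H1}
Let $xz$ be a special edge and $B$ a heavy clique through $z$. Then $\nu=1/(q+1)$, and $\C(x,B)$ consists of $q^2+q+1$ light cliques.
\end{lem}
\begin{proof}
Let $C_1,\dots,C_\tau$ be the light cliques on $xz$, so $\nu=1/\tau$. By Lemma \ref{lem:F}, each $C_i$ shares with $B$ the vertex $z$ and $q$ further points of $P(x,B)$, all with $W(p)-\nu(B)\doteq1/\tau$. By Lemma \ref{lem:cross}, the further points belonging to different $C_i$ are distinct. These $1+\tau q$ points exhaust the sum $q+1/\tau$ in Proposition \ref{prop:hex}(ii). So all other terms of that sum are negligible.

By Proposition \ref{prop:hex}(i) there is a clique $C\in\C(x,B)$ other than the $C_i$. For any such $C$ and each $i$, Lemma \ref{lem:cross} shows that $C$ is incident with exactly one point common to $C_i$ and $B$, and this point is not $z$. Proposition \ref{prop:hex}(iii) now gives $1\doteq q\nu(C)+1/\tau$. Hence $C$ is light and $\tau=q+1$. The count follows from Proposition \ref{prop:hex}(i).
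\end{proof}

\begin{lem}\label{lem:moment}
Fix a vertex $x$. The mean over $y\in\G_2(x)$ of
$$
\sum_{C}\psi(y,C)\big(\psi(y,C)-1-M(\nu)\big)
$$
is negligible, where $C$ runs over the light cliques of $\C(x,y)$. The same holds for the heavy cliques.
\end{lem}
\begin{proof}
The total over $y$ equals $\sum_{z\in\G(x)}\sum_{C\ni x,z}\sum_{y\in\G(z)\cap\G_2(x)}(\psi(y,C)-1-M(\nu))$. The sets $\G(z)\cap\G_2(x)$ and $\G(z)\setminus C$ differ by $\lesssim X$ vertices, and $M(\nu)=M(1-\nu)$. By Lemma \ref{lem:clique}(iii), each inner sum is a negligible multiple of $k$. Finally $|\G_2(x)|\gtrsim k^2$.
\end{proof}

\begin{lem}\label{lem:q4}
Proposition {\rm\ref{prop:weights}(iii)} does not occur with $q=4$.
\end{lem}
\begin{proof}
Suppose it does, and let $x$ lie on a special edge. By Lemma \ref{lem:H1} no heavy clique contains $x$. So for $y\in\G_2(x)$ the set $\C(x,y)$ consists of $15$ light cliques, and each of the $25$ vertices of $\mu(x,y)$ lies in three of them.

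There are $\lesssim k$ pairs in $\G(x)$ that lie in two large cliques through $x$, and each pair has $a_1$ common neighbors. So for all but a negligible fraction of the $y$, the set $\mu(x,y)$ contains no such pair. For these $y$, join two members of $\C(x,y)$ if they share a vertex of $\mu(x,y)$. The result is a graph with $v=15$ vertices and $e=75$ edges, in which $C$ has degree $2\psi(y,C)$. By de Caen's inequality \cite{dC}, the sum of the squared degrees is at most $e(2e/(v-1)+v-2)<1780$. Thus
$$
\sum_C\psi(y,C)^2<445,\qquad (1+M(\nu))\sum_C\psi(y,C)=\tfrac{59}9\cdot75>491 .
$$
This contradicts Lemma \ref{lem:moment}.
\end{proof}

Consequently $\nu\leq1/(q+1)$, with equality if a special edge exists. By \eqref{e:psi},
\begin{equation}\label{e:light}
\psi(y,C)\leq q+2\qquad\text{for every light clique $C$ and every $y\notin C$}.
\end{equation}

\begin{lem}\label{lem:H2}
Let $xz$ be an ordinary edge with light clique $C$. Let $B$ be a heavy clique with $z\in B$ and $x\notin B$. Then $\C(x,B)$ consists of $C$ and $q+1$ heavy cliques.
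\end{lem}
\begin{proof}
Let $E$ be the heavy clique on $xz$. Suppose that $C'\neq C$ is a light member of $\C(x,B)$. Then $\C(z,C')$ contains $C,E,B$, whose total weight is $\doteq2-\nu\geq1+q\nu$. By Proposition \ref{prop:hex}(i), $\C(z,C')=\{C,E,B\}$. By Lemma \ref{lem:F}, the cliques $C'$ and $E$ have $q+1$ common points $p$, each with $W(z,p)\doteq1$. The cliques incident with $z$ and $p$ belong to $\C(z,C')$ and include $E$, so they are $C$ and $E$. Thus $C$ is incident with all $q+1$ points, against Lemma \ref{lem:cross}. The count follows from Proposition \ref{prop:hex}(i).
\end{proof}

Let $\partial(x,y)=2$. A path $x,z,y$ has {\it type} $oo$, $os$, $so$ or $ss$ according as its edges $xz$ and $zy$ are ordinary or special.

\begin{lem}\label{lem:oo}
If some path from $x$ to $y$ has type $oo$, then $\C(x,y)$ consists of $q+1$ light and $q+1$ heavy cliques.
\end{lem}
\begin{proof}
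Let $B$ be the heavy clique on the second edge of the path. By Lemma \ref{lem:H2}, $\C(x,B)$ consists of one light clique $C$ and $q+1$ heavy cliques. The rest of $\C(x,y)$ has weight $\doteq q\nu\leq1-\nu$. So it consists of $q$ light cliques or of one heavy clique. In the latter case $C$ is the only light member of $\C(x,y)$. Then $C$ contains $\mu(x,y)$, against \eqref{e:light}.
\end{proof}

\begin{thm}[Ray-Chaudhuri and Sprague \cite{RCS}; Theorem 9.3.9, \cite{BCN}]\label{thm:RCS}
Suppose that a finite partial linear space with connected point graph satisfies the following conditions:
\begin{enumerate}
\item Each line has at least $q^2+q+1$ points, and each point is on more than $q+1$ lines.
\item If a point $y$ has distance $1$ from a line $B$, then exactly $q+1$ lines through $y$ meet $B$.
\item If points $x,y$ have distance $2$, then exactly $q+1$ lines through $x$ have distance $1$ from $y$.
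\end{enumerate}
Then $q$ is a prime power, and for some $e$ and $m$ the points and lines are the $e$-dimensional and $(e+1)$-dimensional subspaces of $\F_q^m$, with inclusion as incidence.
\end{thm}

\begin{lem}\label{lem:grass}
Let $Y$ be a connected induced subgraph of $\G$ whose edges are ordinary and which contains every heavy clique that meets it. Suppose that each vertex of $Y$ lies in more than $q+1$ heavy cliques, and that every path of $\G$ of length two between nonadjacent vertices of $Y$ has type $oo$. Then the vertices and heavy cliques of $Y$ satisfy the hypotheses of Theorem \ref{thm:RCS}.
\end{lem}
\begin{proof}
Let $x,y\in Y$ have distance two. By Lemma \ref{lem:oo} there are $(q+1)^2$ pairs consisting of a light and a heavy member of $\C(x,y)$. Each vertex of $\mu(x,y)$ lies in one such pair, and by Lemma \ref{lem:F} different vertices give different pairs. So all pairs occur, and each heavy $B\in\C(x,y)$ has $\psi(y,B)=q+1$. This gives (iii). It also gives (ii), because two heavy cliques share at most one vertex. Condition (i) is clear.
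\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ordinary}]
Apply Lemma \ref{lem:grass} and Theorem \ref{thm:RCS} with $Y=\G$. Then $\G$ is a Grassmann graph over $\F_q$. Its diameter and valency identify it as $J_q(n,D)$.
\end{proof}

\section{The partition determined by the special edges}\label{s:partition}

For the rest of the paper we assume that $\G$ has a special edge. Then $\nu=1/(q+1)$. We measure weights in units of $\nu$, so that light cliques have weight $1$ and heavy cliques weight $q$. The set $\C(x,y)$ has weight $(q+1)^2$, and $\C(x,C)$ has weight $2q+1$ when $C$ is light. By Lemma \ref{lem:cross}, two special edges at the same vertex lie in at most one common large clique.

\begin{prop}\label{prop:parity}
Let $\partial(x,y)=2$. Then exactly one of the following holds:
\begin{enumerate}
\item $\C(x,y)$ consists of $q+1$ light and $q+1$ heavy cliques. At most one path from $x$ to $y$ has type $ss$, and all others have type $oo$.
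\item $\C(x,y)$ consists of $q^2+q+1$ light cliques and one heavy clique. Each path from $x$ to $y$ has type $os$ or $so$, and each of these types occurs at least $q$ times.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that some path has type $so$, and let $B$ be the heavy clique on its second edge. By Lemma \ref{lem:H1}, $\C(x,B)$ consists of $q^2+q+1$ light cliques. The rest of $\C(x,y)$ consists of $q$ light cliques or of one heavy clique. By \eqref{e:psi}, $\psi(x,B)\leq q^2+q+1$.

Let $z\in\mu(x,y)\setminus B$ with $xz$ special. By Lemma \ref{lem:cross} with $w=B$, exactly one clique on $xz$ lies in $\C(x,B)$. So the other $q$ cliques form the rest of $\C(x,y)$, and there is at most one such $z$. If the rest consisted of light cliques, then $xz$ would be special for all $z\in\mu(x,y)$, and $|\mu(x,y)|\leq q^2+q+2<(q+1)^2$. Hence the rest is one heavy clique, and no such $z$ exists. So there is no path of type $ss$, and there are at most $q^2+q+1$ of type $so$. By Lemma \ref{lem:oo} there is none of type $oo$. Thus at least $q$ paths have type $os$, and by symmetry (ii) holds.

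Suppose now that no path has type $os$ or $so$. Assume that all have type $ss$. Three special edges at $y$ need at least $3q>2q+1$ cliques, so $\psi(y,C)\leq2$ for each light $C\in\C(x,y)$. Summing over $C$ gives $(q+1)^3\leq2(q+1)^2$, which is false. So Lemma \ref{lem:oo} applies. The middle vertex of a path of type $ss$ lies in all $q+1$ light members of $\C(x,y)$, so there is at most one such path. Thus (i) holds.
\end{proof}

Suppose that there is a path $x,z,y$ of type $ss$. By Lemma \ref{lem:F}, the other $q^2+2q$ vertices of $\mu(x,y)$ occupy all but one of the $(q+1)^2$ pairs of a light and a heavy member of $\C(x,y)$. Therefore:
\begin{equation}\label{e:ss}
\begin{minipage}{0.85\textwidth}
$z$ is adjacent to all other vertices of $\mu(x,y)$. Some heavy member of $\C(x,y)$ has $\psi=q$. One light member has $\psi=q+1$ and the others have $\psi=q+2$.
\end{minipage}
\end{equation}

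\begin{lem}\label{lem:Rq}
$n=2D+1$.
\end{lem}
\begin{proof}
Otherwise $q=2$ and $R=4$, by Proposition \ref{prop:weights} and Lemma \ref{lem:q4}. Then $1+M(\nu)=34/9$. The function $\psi(\psi-34/9)$ equals $8/9$ at $\psi=4$, is at most $-7/3$ at $\psi=1,2,3$, and vanishes at $0$. We show that its sum over the light members of $\C(x,y)$ is always at most $-5/9$, contrary to Lemma \ref{lem:moment}.

In Proposition \ref{prop:parity}(i) the values of $\psi$ are $(3,3,3)$ or $(4,4,3)$, and the claim holds. In case (ii) there are seven light cliques. Each of them contains the middle vertex of at most one path of type $os$, by Lemma \ref{lem:F}, and of at most three paths of type $so$. There are at least two paths of type $so$, so at least five light cliques have $\psi\geq1$. If four had $\psi=4$, there would be at least $4$ paths of type $os$ and at least $12-\binom42=6$ of type $so$, whereas $c_2=9$. So the sum is at most $3\cdot\frac89-2\cdot\frac73$.
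\end{proof}

Let $\rho(x)$ be the fraction of the edges at $x$ that are ordinary.

\begin{prop}\label{prop:UL}
The vertex set of $\G$ has a partition $U\cup L$ into nonempty sets such that $\rho(x)\doteq1$ for $x\in U$ and $\rho(x)\doteq1/q$ for $x\in L$. An edge is special if and only if it joins $U$ to $L$.
\end{prop}
\begin{proof}
Let $h(x)$ and $l(x)$ be the numbers of heavy and light cliques through $x$. Counting the edges at $x$ gives
\begin{equation}\label{e:hl}
\frac{q\,h(x)\,\nu a_1}k\doteq\rho(x),\qquad\frac{l(x)\,\nu a_1}k\doteq q+1-q\rho(x).
\end{equation}

Let $xz$ be ordinary. By Lemma \ref{lem:H2}, each heavy clique containing $z$ but not $x$ has distance $2$ from exactly $q$ heavy cliques containing $x$ but not $z$, and conversely. So $h(x)=h(z)$ and $\rho(x)\doteq\rho(z)$.

Let $xz$ be special, and let $C$ be a light clique containing $z$ but not $x$. Then $\C(x,C)$ consists of the $q+1$ cliques on $xz$ and a remainder of weight $q$. We claim that the remainder is one heavy clique. Choose $y\in C\cap\G_2(x)$. In case (i) of Proposition \ref{prop:parity} the claim is clear. In case (ii) the edge $zy$ is ordinary; let $B$ be its heavy clique. By Lemma \ref{lem:H1}, a light clique in the remainder would have distance $2$ from $B$ as well as from $C$. By Lemmas \ref{lem:F} and \ref{lem:cross} it would be incident with a point $p\neq z$ common to $B$ and $C$. Then both $p$ and $z$ would have distance $2$ from $x$, against Lemma \ref{lem:cross}. This proves the claim.

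By Lemma \ref{lem:H1}, each heavy clique through $x$ has distance $2$ from exactly $q^2$ such cliques $C$. Hence $q^2h(x)=l(z)-q-1$, and \eqref{e:hl} yields
\begin{equation}\label{e:sum}
\rho(x)+\rho(z)\doteq1+\frac1q .
\end{equation}

By Lemma \ref{lem:Rq} we have $M(\nu)=q$. For every $y\in\G_2(x)$, the weighted mean of $\psi(y,C)$ over $\C(x,y)$ is $q+1$. So Lemma \ref{lem:moment} says that the mean over $y$ of the weighted sum of $(\psi(y,C)-q-1)^2$ is negligible. By \eqref{e:ss}, only a negligible fraction of the $y\in\G_2(x)$ are reached by a path of type $ss$. By \eqref{e:sum}, all vertices joined to $x$ by a special edge have the same value of $\rho$ up to a negligible error. Therefore $(1-\rho(x))(1-\rho(z))\doteq0$. Together with \eqref{e:sum}, this shows that one of $\rho(x),\rho(z)$ is $\doteq1$ and the other is $\doteq1/q$. A vertex on no special edge has $\rho=1$. The result follows.
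\end{proof}

\begin{prop}\label{prop:trace}
Let $x\in U$ and suppose that $\Lambda=\G(x)\cap L$ is nonempty. Then $\Lambda=C\cap L$ for a light clique $C$ through $x$, and $|\Lambda|\gtrsim X$.
\end{prop}
\begin{proof}
Let $z\in\Lambda$ and let $B$ be a heavy clique through $z$, so $B\subseteq L$. Choose $y\in B\cap\G_2(x)$. Proposition \ref{prop:parity}(ii) holds for this pair, and $B$ is the only heavy member of $\C(y,x)$. So $B$ contains at least $q$ vertices of $\Lambda$. By Lemma \ref{lem:cross}, each of them lies in a light clique on $xz$. Since $h(z)\gtrsim X$, one of the $q+1$ light cliques on $xz$ contains $\gtrsim X$ vertices of $\Lambda$.

It remains to show that two distinct light cliques $C,C'$ through $x$ cannot both contain $\gtrsim X$ vertices of $\Lambda$. If they did, there would be $\gtrsim X^2$ nonadjacent pairs $z\in C\cap\Lambda$, $z'\in C'\cap\Lambda$. For each of them the path $z,x,z'$ has type $ss$. By \eqref{e:ss}, the other $q^2+2q$ vertices of $\mu(z,z')$ belong to $\Lambda$. By \eqref{e:light}, at least $q^2-2\geq2$ of them lie outside $C\cup C'$. A vertex outside $C\cup C'$ arises from $\lesssim1$ pairs. Hence $|\Lambda|\gtrsim X^2$, which contradicts $\rho(x)\doteq1$.
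\end{proof}

\section{Proof for Theorem \ref{thm:special}}\label{s:special}

\begin{prop}\label{prop:fibers}
The number $q$ is a prime power. There is a $2D$-dimensional space $H$ over $\F_q$ such that the following statements hold:
\begin{enumerate}
\item The graph induced on $L$ is the Grassmann graph on the $(D-1)$-dimensional subspaces of $H$.
\item For each $x\in U$ there is a $D$-dimensional subspace $\pi(x)$ of $H$ such that $\G(x)\cap L$ is the set of hyperplanes of $\pi(x)$.
\item For each $D$-dimensional subspace $T$ of $H$, the fiber $\pi^{-1}(T)$ is a clique with $q^D$ vertices.
\item If $\pi(x)=T\neq T'$, then $x$ has $q$ neighbors in $\pi^{-1}(T')$ when $\dim(T\cap T')=D-1$, and none otherwise.
\end{enumerate}
\end{prop}
\begin{proof}
Let $L_0$ be a connected component of $L$. By Proposition \ref{prop:trace}, no two nonadjacent vertices of $L$ have a common neighbor in $U$. So Lemma \ref{lem:grass} and Theorem \ref{thm:RCS} apply to $L_0$. In the notation of that theorem, a heavy clique has $[e+1]$ vertices and $h(z)=[m-e]$. Comparison with $\nu(B)\doteq q/(q+1)$ and \eqref{e:hl} gives $e=D+1$ and $m=2D$. By duality, $L_0$ is the graph of $(D-1)$-dimensional subspaces of a $2D$-dimensional space $H$. Its maximal cliques are the heavy cliques and the sets $\hat T$ of hyperplanes of the $D$-dimensional subspaces $T$.

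Each $\hat T$ has $[D]$ vertices, so it lies in a unique large clique $C_T$, and $C_T\cap L=\hat T$. By Lemma \ref{lem:clique}(ii) the clique $C_T$ also meets $U$, so it is light. Let $U_0$ be the set of vertices of $U$ with a neighbor in $L_0$. For $x\in U_0$, Proposition \ref{prop:trace} shows that $\G(x)\cap L$ is a clique of $L_0$ with $\gtrsim X$ vertices inside a light clique through $x$. It cannot lie in a heavy clique, so it lies in some $\hat T$, and the light clique is $C_T$. Hence $\G(x)\cap L=\hat T$. Put $\pi(x)=T$. Then $\pi^{-1}(T)=C_T\cap U$ is a nonempty clique.

Let $\pi(x)=T$ and let $x'\in U$ be adjacent to $x$. Every $u\in\hat T$ is adjacent to $x'$ or, by Proposition \ref{prop:parity}(ii), to a vertex of $\G(x')\cap L$. So $x'\in U_0$. Thus $U_0\cup L_0$ is closed under adjacency, whence $U=U_0$ and $L=L_0$. This proves (i) and (ii). Moreover every hyperplane of $T$ meets $\pi(x')$ in dimension at least $D-2$, which forces $\dim(T\cap\pi(x'))\geq D-1$.

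Now let $u_0=T\cap T'$ have dimension $D-1$. The set $\C(x,C_{T'})$ has weight $2q+1$ and contains the $q+1$ light cliques on $xu_0$, one of which is $C_T$. Let $x'$ be a neighbor of $x$ in $\pi^{-1}(T')$. The two cliques on $xx'$ belong to $\C(x,C_{T'})$. So the heavy one does not depend on $x'$, and the light one contains $u_0$ and differs from $C_T$. Two such neighbors with the same light clique would span an edge lying in a heavy clique and two light cliques, which is impossible. So $x$ has at most $q$ neighbors in $\pi^{-1}(T')$.

Choose a hyperplane $u\neq u_0$ of $T'$. Then $\partial(x,u)=2$, and $q+1$ vertices of $\mu(x,u)$ lie in $L$. The other $q^2+q$ lie in the fibers over the $q+1$ subspaces of dimension $D$ between $u$ and $T+u$, one of which is $T'$. So each of these fibers contains exactly $q$ of them. This proves (iv). Finally, the number of neighbors of $x$ in its own fiber is $k-[D]-q\cdot q[D]^2=q^D-1$, which proves (iii).
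\end{proof}

We need one more published result. The {\it width} $w$ of a set of vertices is the largest distance between two of its members. Its {\it dual width} $w^*$ is the largest $i$ such that the characteristic vector has a nonzero component in the $i$th eigenspace, in the $Q$-polynomial ordering.

\begin{thm}[Tanaka \cite{Tan}]\label{thm:Tanaka}
Let $n>2D$. A nonempty set of vertices of $J_q(n,D)$ with $w+w^*=D$ consists of all vertices containing a fixed subspace of dimension $w^*$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:special}]
By Lemma \ref{lem:Rq} and Proposition \ref{prop:fibers}, $n=2D+1$ and $q$ is a prime power. Let $L'$ be the set of $(D+1)$-dimensional subspaces of $H$. Define a graph $\G'$ on $U\cup L'$ as follows. It agrees with $\G$ on $U$ and is the Grassmann graph on $L'$. A vertex $x\in U$ is adjacent to $Y\in L'$ if and only if $\pi(x)\subset Y$.

We first show that $\G'$ is distance-regular and satisfies \eqref{e:array}. Regard $H$ as a hyperplane of $\F_q^{2D+1}$, and put $\tilde J=\tilde J_q(2D+1,D)$ and $J=J_q(2D+1,D+1)$. The graph $\tilde J$ has the properties listed in Proposition \ref{prop:fibers}, with $\pi(x)=x\cap H$, and the construction above turns it into $J$. Identify $U$ with the set of $(D+1)$-dimensional subspaces not contained in $H$, by any bijection that preserves $\pi$. Let $A,A',A_{\tilde J},A_J$ be the adjacency matrices of $\G,\G',\tilde J,J$.

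Let $Z$ be the space of functions supported on $U$ with sum zero on each fiber. By Proposition \ref{prop:fibers}, $Z$ is invariant under all four matrices. On $Z$ we have $A=A'$ and $A_{\tilde J}=A_J$. On the orthogonal complement of $Z$ we have $A=A_{\tilde J}$ and $A'=A_J$. So for every polynomial $f$, the matrices $f(A')-f(A_J)$ and $f(A)-f(A_{\tilde J})$ are supported on $U\times U$ and agree there.

Let $f_0,\dots,f_D$ be the distance polynomials of \eqref{e:array}. Two members of $U$ have the same distance in $J$ and $\tilde J$: they are joined by a geodesic of $J$ that avoids $L'$, and each edge of $\tilde J$ changes $\dim x+\dim y-2\dim(x\cap y)$ by at most $2$. Hence $f_i(A')$ agrees with $f_i(A)$ on $U\times U$ and with $f_i(A_J)$ elsewhere. So the $f_i(A')$ are $(0,1)$-matrices whose sum is the all-ones matrix. Since $f_i$ has degree $i$, they are the distance matrices of $\G'$. Thus $\G'$ is distance-regular with the intersection numbers \eqref{e:array}, and everything proved so far applies to it.

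Next we show that $\G'$ has no special edge. Suppose that it has one, and consider its partition from Proposition \ref{prop:UL}. Each heavy clique of $\G$ in $U$ lies in a heavy clique of $\G'$, so the vertices of $U$ have $\rho\doteq1$ in $\G'$ too. By Proposition \ref{prop:fibers}(i) the other part of the partition has $|L|=|L'|$ vertices, so it is $L'$. Hence all edges of $\G'$ between $U$ and $L'$ are special. Now take a heavy clique $B\subseteq U$ of $\G$. The subspaces $\pi(x)$ with $x\in B$ meet pairwise in dimension at least $D-1$. They have no common hyperplane, since $B$ is a maximal clique of $\G$. So they lie in some $Y\in L'$. Then $B\cup\{Y\}$ is contained in a heavy clique of $\G'$, a contradiction.

By Theorem \ref{thm:ordinary} there is an isomorphism $\varphi:\G'\to J$. The set $L'$ has width $D-1$ and dual width $1$ in $J$. It has the same width and dual width in $\G'$, because $A'=A_J$ on the orthogonal complement of $Z$. By the dual form of Theorem \ref{thm:Tanaka}, $\varphi(L')$ is the set of $(D+1)$-dimensional subspaces of a hyperplane $H^*$. By Chow's theorem \cite[Theorem 9.3.1]{BCN}, and since $2D\neq2(D+1)$, the restriction of $\varphi$ to $L'$ is induced by a semilinear bijection $g:H\to H^*$. Comparing the neighbors of $x$ in $L'$ with those of $\varphi(x)$ in $\varphi(L')$ gives
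$$
\varphi(x)\cap H^*=g(\pi(x))\qquad\text{for all $x\in U$}.
$$
Therefore the map that sends $x\in U$ to $\varphi(x)$ and $u\in L$ to $g(u)$ is an isomorphism from $\G$ onto the twisted Grassmann graph defined by $H^*$.
\end{proof}

This completes the proof of Theorem \ref{thm:main}. Our argument says nothing about small diameters, and it uses the value $c_2=(q+1)^2$ from Section \ref{s:ordinary} on. Two questions remain.

\begin{prob}
Does Theorem \ref{thm:main} hold for all $D\geq3$? Are the bilinear forms graphs on $D\times e$ matrices over $\F_q$ determined by their intersection numbers for all $e\geq D$ when $D$ is large?
\end{prob}

\end{document}
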